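\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\title{Conduction or broken time reversal at the edge \\ of interacting quantum spin Hall systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\CM}{{\mathbb C}}
\newcommand{\HM}{{\mathbb H}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\Aa}{{\cal A}}
\newcommand{\Ee}{{\cal E}}
\newcommand{\Gg}{{\cal G}}
\newcommand{\Ll}{{\cal L}}
\newcommand{\Mm}{{\cal M}}
\newcommand{\Oo}{{\cal O}}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\one}{{\bf 1}}
\newcommand{\Ind}{{\rm Ind}_2}
\newcommand{\Ran}{{\rm Ran}}
\newcommand{\Ker}{{\rm Ker}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\wH}{\widehat{H}}
\newcommand{\wo}{\widehat{\omega}}
\newcommand{\wO}{\widehat{\Omega}}
\newcommand{\wk}{\widehat{\kappa}}
\newcommand{\wP}{\widehat{P}}
\newcommand{\qed}{\hfill$\Box$\vspace{.2cm}}

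\begin{document}

\maketitle

\begin{abstract}
Interacting lattice fermions in the quantum spin Hall phase are considered on a half-plane, with disorder and interactions of arbitrary strength at the boundary. It is proved that a non-degenerate ground state which approaches the bulk state either breaks time-reversal symmetry or conducts along the edge. In the second case the conductance integral $\int_0 G(E)\,dE/E$, which stays bounded in an insulator, diverges, and every edge segment of length $\ell$ carries an excitation of energy $\Oo(1/\ell)$. Spin need not be conserved. The proof rests on a many-body bulk-edge correspondence for the $\ZM_2$-index. The hypotheses on the bulk and the approach to the bulk state are verified for all weakly interacting insulators of Kane-Mele type, whatever the interaction at the edge.
\end{abstract}

\section{Resum\'e and discussion}

The interest of the quantum spin Hall phase of Kane and Mele \cite{KM} lies in its boundary, which is supposed to conduct however dirty it is. Schulz-Baldes \cite{SB1} proved that spin edge currents survive disorder and a weak violation of spin conservation. He also stressed that localized states can carry such currents, so that conduction is a separate question. For independent particles much is known about it by now. The $\ZM_2$-index of the bulk equals an edge index \cite{GP}, and it forces absolutely continuous edge spectrum \cite{BC,DSZ}. For Hall insulators this spectrum even persists in a mobility gap \cite{BY}.

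\vspace{.2cm}

The mechanism behind the protection of the helical edge is that time reversal forbids the backscattering of a single electron. It does not forbid the backscattering of two. Bosonization indeed predicts that strong interactions can make the edge insulating, with or without a gap \cite{WBZ,XM,CNR}. What is believed to remain true, on the basis of these calculations and of flux threading arguments \cite{FK,LS}, is that the edge has to break time-reversal symmetry spontaneously in order to become an insulator. This paper proves that dichotomy for lattice fermions.

\vspace{.2cm}

\noindent {\bf Theorem} {\it Consider a gapped system of interacting fermions in the quantum spin Hall phase, restricted to a half-plane by arbitrary finite-range boundary terms which conserve charge and are time-reversal invariant. A non-degenerate ground state which approaches the bulk state either breaks time-reversal symmetry, or its edge is gapless and conducting.}

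\vspace{.2cm}

The precise statement is Theorem~\ref{theo-main}. A disordered edge is usually gapless even when all its states are localized, so the main point is the word {\it conducting}. It refers to the Kubo conductance $G(E)$ of a cross section of the edge at frequency $E$, and it means that $\int_0G(E)\,dE/E$ diverges. This happens at every cross section if the system is statistically homogeneous or has finite compressibility. It rules out a gap, Mott's law, and any other power law vanishing of $G$. Theorem~\ref{theo-weak} shows that the remaining hypotheses hold for a weakly interacting bulk, such as the disordered Kane-Mele model with a small Hubbard term. No smallness is required at the edge.

\vspace{.2cm}

The closest rigorous results known to the author are of two kinds. Renormalization group methods describe edge transport in detail for weak, translation invariant and spin conserving interactions \cite{MP,AMP}. Bachmann, Bols and Rahnama \cite{BBR} extended the bulk $\ZM_2$-index to interacting states by inserting a flux $\pi$, and so proved that the quantum spin Hall phase remains distinct from the trivial one. Their work concerns the bulk. The present result concerns the boundary and is non-perturbative there.

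\vspace{.2cm}

The idea of the proof is as follows. Rotate the phase of the electrons by an angle which increases from $0$ to $2\pi$ along the edge, after dressing the charge so that the bulk is not disturbed. In every time-reversal invariant state which approaches the bulk state, this twist is implemented by a unitary $U$, and time reversal maps $U$ to $\pm U^*$. The sign is the $\ZM_2$-index of the bulk (Theorem~\ref{theo-bec}, which involves no edge Hamiltonian). In an insulator the twist would have a symmetric root, and then the sign would be $+$. Several ingredients are borrowed. The twist is that of Lieb, Schultz and Mattis \cite{LSM}, and its role is the one predicted in \cite{FK,LS}. Dressed charges are a standard tool in the many-body quantum Hall effect \cite{BBDF}. That bounded charge fluctuations can force symmetry breaking in one dimension was shown, for translations, by Aizenman, Goldstein and Lebowitz \cite{AGL}.

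\vspace{.2cm}

The result does not give a positive lower bound on the conductance at zero frequency. No universal bound is expected, because the conductance of a helical Luttinger liquid can be arbitrarily small. Fractional phases and a bulk with only a mobility gap are not treated.

\section{Models and hypotheses}

Let $\hh=\ell^2(\ZM^2)\otimes\CM^L$, and let $\Theta$ be an on-site anti-unitary with $\Theta^2=-\one$. The observables form the CAR algebra $\Aa$ generated by the operators $c(\phi)$, which are anti-linear in $\phi\in\hh$. The particle number at $x\in\ZM^2$ is $n_x$, and a gauge invariant observable is called neutral. A unitary $s$ on $\hh$ defines an automorphism $\beta_s$ by $\beta_s(c(\phi))=c(s\phi)$. For $X$ and $v-\one$ trace class, with $v$ unitary, $d\Gamma(X)$ and $\Gamma(v)$ denote the usual second quantizations. They lie in $\Aa$, and $\Gamma(v)$ implements $\beta_v$.

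Time reversal is the anti-linear automorphism $\tau$ with $\tau(c(\phi))=c(\Theta\phi)$. It is convenient to work with the linear transpositions
$$
s^t\;=\;\Theta s^*\Theta^{-1}\quad\mbox{on }\hh\;,\qquad A^t\;=\;\tau(A^*)\quad\mbox{on }\Aa\;.
$$
They reverse products, and $\Gamma(v)^t=\Gamma(v^t)$. A state $\omega$ is time-reversal invariant if $\omega(A^t)=\omega(A)$. Then $\tau$ is anti-unitarily implemented in the GNS representation, and the transposition extends to a weakly continuous map of the von Neumann algebra $\Aa''$. The symbol of the representation is always suppressed.

\vspace{.2cm}

Write $\langle r\rangle=1+|r|$, and let $\Oo(r^{-\infty})$ stand for a quantity bounded by $C_n\langle r\rangle^{-n}$ for every $n$. An observable is {\it localized at $x$} if for each $r$ it is within $\Oo(r^{-\infty})$ of an observable supported in the ball $B_r(x)$. For families, the norms and the constants $C_n$ are understood to be uniformly bounded. It is localized at $x$ {\it with size $\epsilon$} if this holds after division by $\epsilon$. An {\it interaction} is a formal sum $\sum_x\Phi_x$ of neutral self-adjoint operators with $\Phi_x$ localized at $x$. A {\it Hamiltonian} is an interaction of finite range with $\tau(\Phi_x)=\Phi_x$. Translation invariance is not assumed, so that a Hamiltonian may be any realization of a disordered system.

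The following standard consequences of the Lieb-Robinson bound \cite{NSY1,NSY2} are used throughout.

\begin{itemize}
\item[(L1)] The graded commutator of observables localized at $x$ and $y$ is localized at $x$ with size $\Oo(|x-y|^{-\infty})$.
\item[(L2)] The evolution generated by a time-dependent interaction preserves localization, uniformly for bounded times. For the evolution $\alpha_t$ of a Hamiltonian the bounds grow polynomially in $t$. Hence $A\mapsto\int w(t)\alpha_t(A)\,dt$ preserves localization for every Schwartz function $w$.
\item[(L3)] If two generators agree on $B_r(x)$ up to $\Oo(r^{-\infty})$, then the images in (L2) of an observable localized at $x$ differ by $\Oo(r^{-\infty})$.
\end{itemize}

A ground state of a Hamiltonian $H$ is a state with $\omega(A^*[H,A])\geq0$ for all local $A$. In its GNS representation the dynamics has a generator, again called $H$, with $H\geq 0$ and $H\Omega=0$. The ground state is {\it non-degenerate} if $\Ker(H)=\CM\,\Omega$. The representation is then irreducible, because its commutant commutes with $H$ \cite[Proposition 5.3.19]{BR}. If $H$ has only one ground state, this state is non-degenerate and time-reversal invariant.

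\vspace{.2cm}

\noindent {\bf Gap hypothesis:} {\it The bulk Hamiltonian $H$ has a non-degenerate ground state $\omega$, and its GNS generator has no spectrum in $(0,\Delta)$ for some $\Delta>0$.}

\vspace{.2cm}

Let $\HM=\{x\in\ZM^2:x_2\geq0\}$. A {\it half-plane Hamiltonian} $\wH=\sum_xh_x$ is a Hamiltonian whose terms with $x\in\HM$ are supported in $\HM$ and coincide with those of $H$ beyond some finite depth. The sites outside $\HM$ are kept as decoupled empty sites by setting $h_x=n_x$ there. An {\it edge state} of $\omega$ is a state $\wo$ in which these sites are empty and
\begin{equation}
\label{eq-edgestate}
|\wo(A)-\omega(A)|\;\leq\;\|A\|\,\Oo(x_2^{-\infty})
\qquad\mbox{for $x\in\HM$ and $A$ supported in }B_{x_2/2}(x)\;.
\end{equation}
The same bound then holds for observables localized at $x$. Condition \eqref{eq-edgestate} expresses that the interior of the sample is in the phase $\omega$. It says nothing about the vicinity of the edge.

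\section{The $\ZM_2$-index and the quantum spin Hall phase}

Let $P$ be a projection on $\hh$ which commutes with $\Theta$ and has matrix elements of order $\Oo(|x-y|^{-\infty})$. Let $P^\perp=\one-P$, and let $\omega_P$ be the quasi-free state in which $\Ran(P)$ is filled. For Fredholm operators with $T^t=T$, the parity of $\dim\Ker(T)$ is invariant under norm continuous homotopies and compact perturbations within this class, and under $T\mapsto T^*$ \cite{SB2}. With $F$ the multiplication by the phase of $x_1+\imath x_2$, one sets
$$
\Ind(P)\;=\;\dim\Ker(PFP+P^\perp)\;\;\mbox{mod }2\;.
$$
For spin $\frac12$ this is the parity of the spin Chern numbers of \cite{SB1} whenever the latter are defined \cite{SB2}. In particular it equals $1$ for the Kane-Mele model in its non-trivial regime.

A {\it symmetric deformation} is the time-one automorphism $\kappa$ of a continuously time-dependent interaction with $\tau(\Phi_x(s))=-\Phi_x(s)$. It commutes with $\tau$ and with the gauge group. The ground states along a smooth, uniformly gapped path of Hamiltonians are related by such automorphisms \cite{BMNS,NSY1}. This is the reason for the usual definition of an interacting phase, which is adopted here.

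\vspace{.2cm}

\noindent {\bf Quantum spin Hall hypothesis:} {\it One has $\omega=\omega_P\circ\kappa$ with a symmetric deformation $\kappa$ and $\Ind(P)=1$.}

\vspace{.2cm}

The deformation need not be small. The next result provides concrete systems to which everything below applies.

\begin{theo}
\label{theo-weak}
Let $h$ be a bounded self-adjoint operator of finite range on $\hh$ which commutes with $\Theta$ and has no spectrum in $(-\Delta_0,\Delta_0)$. Let $P$ be its negative spectral projection and $V$ any Hamiltonian. There is $\lambda_0>0$ such that for $|\lambda|\leq\lambda_0$ the Hamiltonian $H=d\Gamma(h)+\lambda V$ has the following properties.

\vspace{.1cm}

\noindent {\rm (i)} It has a unique ground state $\omega$. The Gap hypothesis holds with $\Delta=\Delta_0/2$, and $\omega=\omega_P\circ\kappa$ for a symmetric deformation $\kappa$.

\vspace{.1cm}

\noindent {\rm (ii)} Every ground state of every half-plane Hamiltonian $\wH$ is an edge state of $\omega$.
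\end{theo}

The stability of the gap is known \cite{Has,DS}, and statements like (ii) are known for spin systems \cite{HTW,BDDF}. Section~\ref{sec-weak} contains a short proof of both parts, adapted from the theory of dissipative dynamics \cite{MZ,Zha}.

\section{Edge currents}

Let $\wo$ be an edge state which is a ground state of $\wH$, with GNS vector $\wO$. The current through the cross section at $b\in\ZM$ is the time derivative of the charge to the right of it:
$$
J_b\;=\;\sum_{x\in\HM}j_{b,x}\;,\qquad j_{b,x}\;=\;\imath\sum_{y\in\HM,\;y_1\geq b}[h_x,n_y]\;.
$$
The local operators $j_{b,x}$ vanish unless $x_1$ is within a bounded distance of $b$. Let $\chi$ be the spectral projection of $\wH$ on $(0,\Delta/2]$. Only the edge responds at these frequencies. Indeed, for $A$ localized at $x\in\HM$,
\begin{equation}
\label{eq-inert}
\|\chi A\,\wO\|\;=\;\Oo(x_2^{-\infty})\;.
\end{equation}
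To see this, choose a Schwartz function $w$ such that $\hat w(E)=\int w(t)e^{\imath tE}dt$ equals $1$ on $[0,\Delta/2]$ and is supported in $(-\Delta,\Delta)$. Let $A_w$ and $\widehat A_w$ be the averages with weight $w$ of the evolution of $A-\omega(A)$ under $H$ and $\wH$. Then $\omega(A_w^*A_w)=0$ by the Gap hypothesis, so that $\wo(\widehat A_w^*\widehat A_w)=\Oo(x_2^{-\infty})$ by (L3) and \eqref{eq-edgestate}. Finally $\chi A\wO=\chi\widehat A_w\wO$.

By \eqref{eq-inert} the vectors
$$
\xi_b\;=\;\sum_{x\in\HM}\chi\,j_{b,x}\,\wO\;,\qquad\qquad
\zeta(f)\;=\;\sum_{x\in\HM}f(x_1)\,\chi\,n_x\,\wO
$$
are given by absolutely convergent sums, for every finitely supported $f:\ZM\to[0,1]$. Let $\mu_b$ be the spectral measure of $\wH$ in the vector $\xi_b$. By the Kubo formula, in units $e=\hbar=1$, the dissipative conductance for an alternating voltage applied across the section is the measure $G_b(dE)=\pi E^{-1}\mu_b(dE)$. The quantity of interest is
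$$
I(b)\;=\;\frac{1}{\pi}\int_{(0,\Delta/2]}\frac{G_b(dE)}{E}\;=\;\|\wH^{-1}\xi_b\|^2\;\in\;[0,\infty]\;.
$$
Equivalently, $2I(b)$ is the long-time average of $\|\int_0^te^{\imath s\wH}\xi_b\,ds\|^2$, the low-frequency variance of the charge transmitted through the section. For a gapped edge $I(b)$ is bounded in $b$. It is finite under Mott's law, while a constant conductance makes it diverge logarithmically.

The edge is said to have {\it finite compressibility} if the static response to a potential satisfies $\|\wH^{-1/2}\zeta(f)\|^2\leq C\sum_bf(b)^2$ for all $f$ as above. The main result can now be stated.

\begin{theo}
\label{theo-main}
Suppose that the Gap hypothesis and the Quantum spin Hall hypothesis hold. Let $\wH$ be any half-plane Hamiltonian, and let $\wo$ be an edge state which is a non-degenerate and time-reversal invariant ground state of $\wH$.

\vspace{.1cm}

\noindent {\rm (i)} $I(b)\to\infty$ as $|b|\to\infty$. In particular, if the system is random and $(I(b))_{b\in\ZM}$ is a stationary sequence, then almost surely $I(b)=\infty$ for all $b$.

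\vspace{.1cm}

\noindent {\rm (ii)} If the edge has finite compressibility, then $I(b)=\infty$ for all $b$.

\vspace{.1cm}

\noindent {\rm (iii)} There is a constant $C$ such that for all $a\in\ZM$ and integers $\ell\geq1$ there is a unit vector $\psi$ with
$$
\langle\wO,\psi\rangle\;=\;0\;,\qquad\langle\psi,\wH\psi\rangle\;\leq\;\frac{C}{\ell}\;.
$$
Its state agrees with $\wo$ up to $\Oo(r^{-\infty})$ on observables localized at distance $r$ from the segment $[a,a+\ell]\times\{0\}$.
\end{theo}

Stationarity in (i) holds for a measurable family of Hamiltonians and ground states which is covariant under translations along the edge. Part (ii) needs no homogeneity. It says that no barrier, interacting or not, cuts a compressible edge without producing degeneracy or broken symmetry. The order $1/\ell$ in (iii) is that of a free helical edge. Together with Theorem~\ref{theo-weak} one obtains an unconditional alternative for a weakly interacting bulk with $\Ind(P)=1$: every half-plane Hamiltonian either has more than one ground state, or satisfies (i) to (iii).

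\section{Proof}

\subsection{The dressed charge and the twist}

In this subsection and the next, $\omega=\omega_P\circ\kappa$ and $\wo$ is any time-reversal invariant edge state. No Hamiltonian is involved.

Let $\Pi$ be the projection of $\hh$ on the sites of $\HM$ and $\wP=\Pi P\Pi$. For $f:\HM\to[0,1]$, extended by zero, set
$$
g(f)\;=\;f-[\wP,[\wP,f]]\;.
$$
This operator is self-adjoint, commutes with $\Theta$, is linear in $f$, and $g(1_\HM)=\Pi$. Its matrix elements at depth $x_2$ agree up to $\Oo(x_2^{-\infty})$ with those of
$$
f-[P,[P,f]]\;=\;PfP+P^\perp fP^\perp\;,
$$
which commutes with $P$.

Let $\wk$ be the symmetric deformation generated by the terms $\Phi_x(s)$ of $\kappa$ with $x\in\HM$, after applying the tracial conditional expectation onto the algebra of $\HM$. The state $\varrho=\wo\circ\wk^{-1}$ is time-reversal invariant. By (L3) it is an edge state of $\omega_P$, at least on localized observables, which is all that will be used. Define the dressed charge by
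$$
q_x\;=\;\wk^{-1}\big(d\Gamma(g(1_x))\big)\;,\qquad\qquad Q(f)\;=\;\sum_{x\in\HM}f(x)\,q_x\;,
$$
the latter for finitely supported $f$. The $q_x$ are self-adjoint, neutral, localized at $x$, and $q_x^t=q_x$. The second quantization of a self-adjoint operator commuting with $P$ has variance zero in $\omega_P$. Hence
\begin{equation}
\label{eq-qvar}
\|(q_x-\wo(q_x))\,\wO\|\;=\;\Oo(x_2^{-\infty})\;.
\end{equation}
Furthermore, the dressing only moves charge around:
\begin{equation}
\label{eq-div}
q_x-n_x\;=\;\sum_{y\in\HM}k_{xy}\;,\qquad k_{xy}=-k_{yx}\;,
\end{equation}
where $k_{xy}$ is localized at $x$ with size $\Oo(|x-y|^{-\infty})$. For the contribution of $g(1_x)-1_x$ this follows from $[\wP,1_x]=\sum_y(1_y\wP1_x-1_x\wP1_y)$. The remaining part $\wk^{-1}(n_x)-n_x$ is a time integral of evolved commutators with an interaction $\Phi$. By neutrality these can be written as $[\Phi,n_x]=\sum_y([\Phi_y,n_x]-[\Phi_x,n_y])$. It follows from \eqref{eq-div} that
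\begin{equation}
\label{eq-neutral}
\sum_{y\in\HM}[q_y,A]\;=\;0\qquad\mbox{for neutral localized $A$ in the algebra of }\HM\;.
\end{equation}

A function on $\ZM$ is regarded as a function of $x_1$ on $\HM$. It is called a {\it step} if it has values in $[0,1]$, vanishes near $-\infty$ and equals $1$ near $+\infty$. The twist by the angle $\varphi$ is the automorphism
$$
\sigma_{f,\varphi}\;=\;\wk^{-1}\circ\beta_{\exp(\imath\varphi g(f))}\circ\wk\;.
$$
If finitely supported functions $f_n:\HM\to[0,1]$ converge pointwise to $f$, then $g(f_n)\to g(f)$ strongly. Therefore, in norm for every $A\in\Aa$,
\begin{equation}
\label{eq-twistlimit}
e^{\imath\varphi Q(f_n)}\,A\,e^{-\imath\varphi Q(f_n)}\;\to\;\sigma_{f,\varphi}(A)\;.
\end{equation}

\begin{theo}[Bulk-edge correspondence]
\label{theo-bec}
Let $\wo$ be a time-reversal invariant edge state of $\omega_P\circ\kappa$, let $\Mm=\Aa''$ in its GNS representation, and let $f$ be a step.

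\vspace{.1cm}

\noindent {\rm (i)} The twist $\sigma_{f,2\pi}$ is implemented by a unitary $U\in\Mm$ with $U^t=(-1)^{\Ind(P)}\,U$.

\vspace{.1cm}

\noindent {\rm (ii)} Let $\Ind(P)=1$. Then $\langle\wO,U\wO\rangle=0$. If moreover $\Mm$ is a factor, then the variance of $Q(f_n)$ in $\wo$ tends to infinity for every sequence $f_n$ as in \eqref{eq-twistlimit}.
\end{theo}

This applies to every pure phase, so also to excited or mixed states. For a trivial bulk, (ii) fails. If $P$ is on-site, then $q_x=\wk^{-1}(n_x)$, and all $Q(f)$ have variance zero in the pure edge state $\omega_{\wP}\circ\wk$.

\subsection{Proof of Theorem~\ref{theo-bec}}

The first lemma identifies the one-particle twist with a flux tube at the edge.

\begin{lemma}
\label{lem-index}
Let $f$ be a step and $u=\exp(2\pi\imath\,g(f))$. Then $u^t=u$, and $[P,u]$ is trace class. The norm $\|(u-\one)1_x\|$ vanishes for $x\notin\HM$ and is $\Oo(|x_1|^{-\infty})$. Moreover $\dim\Ker(PuP+P^\perp)=\Ind(P)$ modulo $2$.
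\end{lemma}

\noindent {\bf Proof.} The symmetry is clear. For any $f:\HM\to[0,1]$, Duhamel's formula shows that $\exp(2\pi\imath g(f))$ has rapidly decaying matrix elements. It also shows that those near $x$ are determined up to $\Oo(r^{-\infty})$ by the matrix elements of $g(f)$ in $B_r(x)$. Outside $\HM$ the exponential is $\one$. Where $f$ is locally $0$ or $1$, the operator $g(f)$ is locally $0$ or $\Pi$, and the exponential is again locally $\one$. Deep in $\HM$ it locally commutes with $P$. For a step this gives the bound on $u-\one$, and it shows that the matrix elements of $[P,u]$ decay rapidly in both variables.

For the index, let $\theta:\HM\to[0,1]$ be a smooth function of the polar angle which equals $1$ near the angle $0$ and vanishes near the angle $\pi$. Set $u_s=\exp(2\pi\imath\,g((1-s)f+s\theta))$. By the observations above, the matrix elements of $[P,u_s]$ tend to zero at infinity, so that this commutator is compact. Thus $Pu_sP+P^\perp$, $s\in[0,1]$, is a norm continuous path of symmetric Fredholm operators. As $[\wP,\theta]$ is compact, so is $u_1-e^{2\pi\imath\theta}$. Finally $e^{2\pi\imath\theta}$, which is $1$ outside $\HM$, is a smooth function of the polar angle with winding number $-1$. It can be deformed into $F^*$ through such functions, all of which have compact commutator with $P$.
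\qed

The state $\varrho$ is not quasi-free, so the classical implementability criteria do not apply to it. The next lemma replaces them. It only uses the density matrix of the excitations above $\omega_P$. Set
$$
a(\phi)\;=\;c(P^\perp\phi)+c^*(P\phi)\;.
$$
These operators generate $\Aa$. They satisfy the CAR over the Hilbert space $\hh_P$ obtained from $\hh$ by reversing the complex structure on $\Ran(P)$. For a state $\varrho$ with GNS vector $\Omega_\varrho$ define an operator $0\leq\gamma\leq\one$, commuting with $P$, by
$$
\langle\phi,\gamma\phi\rangle\;=\;\|a(P^\perp\phi)\Omega_\varrho\|^2+\|a(P\phi)\Omega_\varrho\|^2\;.
$$
Let $\Gg$ be the set of unitaries $s$ commuting with $P$ for which $(s-\one)\gamma^{1/2}$ is trace class. It is a group, because $s^*-\one=-s^*(s-\one)$ and $ss'-\one=s(s'-\one)+(s-\one)$. If $\varrho$ is time-reversal invariant, then $\gamma$ commutes with $\Theta$ and $\Gg$ is closed under transposition.

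\begin{lemma}
\label{lem-Y}
Let $\varrho$ be time-reversal invariant. To each $s\in\Gg$ one can associate a unitary $Y(s)\in\Aa''$ implementing $\beta_s$ in such a way that $Y(s)^t=Y(s^t)$ and, for $w\in\Gg$ with $w-\one$ of finite rank,
\begin{equation}
\label{eq-cocycle}
Y(ws)\;=\;\det(w|_{\Ran(P)})^{-1}\;\Gamma(w)\,Y(s)\;.
\end{equation}
\end{lemma}

\noindent {\bf Proof.} Let $s$ be a contraction commuting with $P$ such that $s-\one$ has finite rank. Let $\Gamma_P(s)\in\Aa$ be its second quantization over $\hh_P$. This is a contraction. The map $\Gamma_P$ respects products, adjoints and transposes, and
\begin{equation}
\label{eq-intertw}
\Gamma_P(s)\,a^*(\phi)\;=\;a^*(s\phi)\,\Gamma_P(s)\;,\qquad a(\phi)\,\Gamma_P(s)\;=\;\Gamma_P(s)\,a(s^*\phi)\;.
\end{equation}
For unitary $w$, diagonalizing $w$ gives $\Gamma_P(w)=\det(w|_{\Ran(P)})^{-1}\Gamma(w)$.

Let $s,s'$ be two such contractions and $D=s-s'$. The derivative of $\Gamma_P(s'+tD)$ in $t\in[0,1]$ is
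$$
\sum_ia^*(e_i)\,\Gamma_P(s'+tD)\,a(D^*e_i)\;,
$$
where $(e_i)$ is any orthonormal basis of $\Ran(D)$ consisting of eigenvectors of $P$. Choose the $e_i$ to be eigenvectors of $D\gamma D^*$ as well. Then the numbers $\|a(D^*e_i)\Omega_\varrho\|=\|\gamma^{1/2}D^*e_i\|$ are the singular values of $D\gamma^{1/2}$. Hence
\begin{equation}
\label{eq-Lip}
\|(\Gamma_P(s)-\Gamma_P(s'))\,\Omega_\varrho\|\;\leq\;\|(s-s')\gamma^{1/2}\|_1\;.
\end{equation}

Now let $s\in\Gg$. Call a sequence $s_n$ of such contractions admissible for $s$ if $s_n\to s$ and $s_n^*\to s^*$ strongly, and if both $(s_n-s)\gamma^{1/2}$ and $(s_n^*-s^*)\gamma^{1/2}$ tend to zero in trace norm. Admissible sequences exist. Indeed, rounding to powers of $2$ gives a function $\gamma'$ of $\gamma$ with pure point spectrum and $\gamma\leq\gamma'\leq2\gamma$. Take finite rank projections $p_n\uparrow\one$ commuting with $\gamma'$ and $P$, and put $s_n=\one+p_n(s-\one)p_n$. Then $(s_n-\one)\gamma'^{1/2}=p_n(s-\one)\gamma'^{1/2}p_n$ converges in trace norm, and likewise for the adjoint.

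By \eqref{eq-Lip}, $\Gamma_P(s_n)\Omega_\varrho$ converges, and the limit does not depend on the admissible sequence. By \eqref{eq-intertw}, $\Gamma_P(s_n)A-\beta_s(A)\Gamma_P(s_n)\to0$ in norm for the generators, and hence for all $A\in\Aa$. Therefore $\Gamma_P(s_n)$ converges strongly to a contraction $Y(s)$ with $Y(s)A=\beta_s(A)Y(s)$. Also $Y(s)^*=Y(s^*)$. In the identity
$$
(s_n^*s_n-\one)\gamma^{1/2}\;=\;s_n^*(s_n-s)\gamma^{1/2}+(s_n^*-s^*)\gamma^{1/2}+(s_n^*-s^*)(s-\one)\gamma^{1/2}
$$
each term tends to zero in trace norm. So \eqref{eq-Lip} gives $\|Y(s)\Omega_\varrho\|^2=\lim\varrho(\Gamma_P(s_n^*s_n))=1$. The positive contraction $Y(s)^*Y(s)$ thus fixes $\Omega_\varrho$. As it commutes with $\Aa$, it equals $\one$. The same holds for $s^*$, so that $Y(s)$ is unitary. Finally $s_n^t$ and $ws_n$ are admissible for $s^t$ and $ws$, which gives the two remaining claims.
\qed

\noindent {\bf Proof} of Theorem~\ref{theo-bec}. (i) The states $\wo$ and $\varrho=\wo\circ\wk^{-1}$ have the same GNS space, the same algebra $\Mm$ and the same transposition. It therefore suffices to implement $\beta_u$ in the representation of $\varrho$.

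For a basis vector $\delta_j$ at a site $x\in\HM$, the operators $a(P\delta_j)$ and $a(P^\perp\delta_j)$ are localized at $x$ and annihilate the GNS vector of $\omega_P$. Hence $\|\gamma^{1/2}\delta_j\|=\Oo(x_2^{-\infty})$. By Lemma~\ref{lem-index},
\begin{equation}
\label{eq-utrace}
\|(u-\one)\gamma^{1/2}\|_1\;\leq\;\sum_j\|(u-\one)\delta_j\|\,\|\gamma^{1/2}\delta_j\|\;<\;\infty\;.
\end{equation}

The operator $T=PuP+P^\perp uP^\perp$ is a symmetric trace class perturbation of $u$. Let $T=S|T|$ be its polar decomposition. Then $S$ commutes with $P$, and $S-T$ is trace class. Transposing the decomposition and using $|T|^t=|T^*|$ shows $S^t=S$. Choose an orthonormal basis $(\phi_i)$ of the finite-dimensional space $\Ker(T)$ consisting of eigenvectors of $P$. Then $(\Theta\phi_i)$ is a basis of $\Ker(T^*)$ of the same kind. Set
$$
R\;=\;\sum_i|\Theta\phi_i\rangle\langle\phi_i|\;,\qquad s\;=\;S+R\;.
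$$
The operator $s$ is unitary, commutes with $P$, and differs from $u$ by a trace class operator. So $s\in\Gg$ by \eqref{eq-utrace}. Because $\Theta^2=-\one$, one has $R^t=-R$. Consequently
$$
s^t\;=\;S-R\;=\;w\,s\;,\qquad w\;=\;\one-2RR^*\;.
$$
By Lemma~\ref{lem-index}, $\det(w|_{\Ran(P)})=(-1)^{\Ind(P)}$.

Now put $v=us^*$ and $U=\Gamma(v)Y(s)$. This unitary implements $\beta_u$. From $u=u^t=s^tv^t$ one gets $s^tv^t(s^t)^*=us^*w=vw$. Using Lemma~\ref{lem-Y} and $w^2=\one$,
$$
U^t\;=\;Y(s^t)\,\Gamma(v^t)\;=\;\Gamma(vw)\,Y(ws)\;=\;(-1)^{\Ind(P)}\,\Gamma(v)\,Y(s)\;,
$$
as claimed.

\vspace{.1cm}

(ii) The operators $U$ and $U^t=-U$ have the same expectation in $\wO$, which therefore vanishes.

Suppose that the variances of $Q(f_n)$ are bounded by $C$ along a subsequence. Choose $\varphi=2\pi/m$, with $m$ an integer so large that $C\varphi^2<2$. Let $W\in\Mm$ be a weak limit point, along this subsequence, of the unitaries $\exp(\imath\varphi(Q(f_n)-\wo(Q(f_n))))$. The real part of $\langle\wO,W\wO\rangle$ is at least $1-C\varphi^2/2$, so that $W\neq0$. All the unitaries are symmetric, hence $W^t=W$. By \eqref{eq-twistlimit}, $WA=\sigma_{f,\varphi}(A)W$ for all $A\in\Aa$. So $W^*W$ and $WW^*$ are central, and $W$ is a non-zero multiple of a unitary. Then $W^m$ is a symmetric, non-zero multiple of a unitary in $\Mm$ which implements $\sigma_{f,2\pi}$. In a factor such a unitary is unique up to a phase. This contradicts $U^t=-U$.
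\qed

\subsection{Proof of Theorem~\ref{theo-main}}

From now on $\wo$ is as in Theorem~\ref{theo-main}, so that $\Mm$ is a factor. We shall use that a bounded sequence $Z_n\in\Mm$ with $\|[Z_n,A]\|\to0$ for all $A\in\Aa$ satisfies
\begin{equation}
\label{eq-central}
Z_n-\langle\wO,Z_n\wO\rangle\;\to\;0\qquad\mbox{weakly}\;,
\end{equation}
since all its weak limit points are central.

For finitely supported $f:\ZM\to[0,1]$ let $f^d$ be the function $f(x_1)1_{x_2<d}$ on $\HM$, and set
$$
\Ee(f)\;=\;\sum_{b\in\ZM}\;\sup_{b'\in\ZM}\;\frac{|f(b')-f(b)|^2}{\langle b-b'\rangle^{6}}\;,
\qquad\quad
\eta(f)\;=\;\lim_{d\to\infty}\big(Q(f^d)-\wo(Q(f^d))\big)\,\wO\;.
$$
The limit exists by \eqref{eq-qvar}.

\begin{lemma}
\label{lem-energy}
There is a constant $C$ such that for all such $f$
\begin{eqnarray}
\limsup_{d\to\infty}\;\|\wH^{1/2}\,e^{2\pi\imath Q(f^d)}\,\wO\|^2 & \leq & C\,\Ee(f)\;,\label{eq-E1}\\
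\|\wH^{1/2}\,\eta(f)\|^2 & \leq & C\,\Ee(f)\;,\label{eq-E2}\\
\|\chi\,\eta(f)-\zeta(f)\| & \leq & C\,\sum_b|f(b)-f(b-1)|\;,\label{eq-E3}\\
\imath\,\wH\,\zeta(f) & = & \sum_b\,(f(b)-f(b-1))\,\xi_b\;.\label{eq-E4}
\end{eqnarray}
\end{lemma}

\noindent {\bf Proof.} Write $Q=Q(f^d)$ and, for $|\varphi|\leq2\pi$,
$$
e(\varphi)\;=\;\|\wH^{1/2}e^{\imath\varphi Q}\wO\|^2\;=\;\sum_{x\in\HM}\wo\big(e^{-\imath\varphi Q}h_xe^{\imath\varphi Q}-h_x\big)\;.
$$
Then $e(0)=e'(0)=0$ and $e''(0)=2\|\wH^{1/2}Q\wO\|^2$. Furthermore
$$
e''(\varphi)\;=\;-\sum_{x\in\HM}\wo([B_x,Q])\;,\qquad B_x\;=\;e^{-\imath\varphi Q}\,[h_x,Q]\,e^{\imath\varphi Q}\;.
$$
Let $m(x)=\sup_{y\in\HM}|f^d(y)-f^d(x)|\langle x-y\rangle^{-3}$. By \eqref{eq-neutral}, $[h_x,Q]=\sum_y(f^d(y)-f^d(x))[h_x,q_y]$. So (L1) and (L2) show that $B_x$ is neutral and localized at $x$ with size $m(x)$.

The number $|\wo([B_x,q_y])|$ is bounded by $m(x)\Oo(|x-y|^{-\infty})$ due to (L1), and by $m(x)\Oo(y_2^{-\infty})$ due to \eqref{eq-qvar}. The geometric mean of these bounds is at most $Cm(x)\langle x-y\rangle^{-6}\langle x_2\rangle^{-2}$. Applying \eqref{eq-neutral} once more, now to $B_x$, gives
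$$
|e''(\varphi)|\;\leq\;\sum_{x,y}|f^d(y)-f^d(x)|\;|\wo([B_x,q_y])|\;\leq\;C\sum_{x\in\HM}m(x)^2\,\langle x_2\rangle^{-2}\;.
$$
The pairs $x,y$ which both have depth less than $d$ contribute at most $C\Ee(f)$. The other pairs contribute to $m(x)$ at most a constant times the inverse cube of the distance from $x$ to the top side of a rectangle containing the support of $f^d$. For fixed $f$, their contribution to the sum tends to zero as $d\to\infty$. Taylor's formula gives \eqref{eq-E1}. The bound on $e''(0)$ and lower semicontinuity give \eqref{eq-E2}.

By \eqref{eq-div}, the difference between $Q(f^d)$ and $\sum_xf^d(x)n_x$ is $\frac12\sum_{x,y}(f^d(x)-f^d(y))k_{xy}$. By \eqref{eq-inert}, $\|\chi k_{xy}\wO\|\leq C\langle x-y\rangle^{-6}\langle x_2\rangle^{-2}$. Summing and letting $d\to\infty$ proves \eqref{eq-E3}. Finally apply $\imath\chi\wH$ to $\sum_xf^d(x)n_x\wO$ and write $f=\sum_b(f(b)-f(b-1))1_{[b,\infty)}$. The currents through the top side disappear as $d\to\infty$ by \eqref{eq-inert}, and \eqref{eq-E4} follows.
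\qed

Theorem~\ref{theo-bec}(ii), applied to $f_n^{d_n}$ with $d_n$ growing fast enough, shows that
\begin{equation}
\label{eq-diverge}
\|\eta(f_n)\|\;\to\;\infty\qquad\mbox{whenever }f_n\to1_{[a,\infty)}\mbox{ pointwise}\;.
\end{equation}
Note also that $\eta(f)$ is orthogonal to $\wO$, hence by non-degeneracy to $\Ker(\wH)$. Together with \eqref{eq-E2} this gives
\begin{equation}
\label{eq-split}
\|\eta(f)\|^2\;\leq\;\|\chi\,\eta(f)\|^2+2\,C\,\Delta^{-1}\,\Ee(f)\;.
\end{equation}
Below $C$ denotes changing constants, independent of $a$, $b$ and $\ell$.

\vspace{.2cm}

\noindent {\it Proof of} (i). For $f=1_{[a,b)}$ one has $\Ee(f)\leq C$. By \eqref{eq-E3}, \eqref{eq-E4} and \eqref{eq-split},
$$
\|\eta(1_{[a,b)})\|\;\leq\;I(a)^{1/2}+I(b)^{1/2}+C\;.
$$
If $I(b_n)$ were bounded along a sequence $b_n\to\infty$, the choice $a=b_1$ would contradict \eqref{eq-diverge}. The case $b\to-\infty$ follows by reflecting $x_1$, which does not change $\Ind(P)$. In the stationary case the probability that $I(b)\leq M$ does not depend on $b$ and tends to zero, so it vanishes for every $M$.

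\vspace{.2cm}

\noindent {\it Proof of} (ii). Let $r_b$ be the step which rises linearly from $0$ at $b$ to $1$ at $b+\ell$. For $b>a+\ell$ the function $r_a-r_b$ has slope at most $1/\ell$ and is locally constant outside two intervals of length $\ell$. Hence
\begin{equation}
\label{eq-ramp}
\Ee(r_a-r_b)\;\leq\;C/\ell\;.
\end{equation}

Suppose that $I(a)<\infty$, and let $f_\ell=1_{[a,\infty)}-r_a$. Then $f_\ell\to1_{[a,\infty)}$ pointwise as $\ell\to\infty$, and $\Ee(f_\ell)\leq C$. By \eqref{eq-diverge} and \eqref{eq-split}, a contradiction follows once $\chi\eta(f_\ell)$ is shown to be bounded. Split $\chi=\chi'+\chi''$, where $\chi'$ corresponds to the energies in $(0,1/\ell]$. By \eqref{eq-E3} and finite compressibility,
$$
\|\chi'\eta(f_\ell)\|\;\leq\;C+\ell^{-1/2}\,\|\wH^{-1/2}\zeta(f_\ell)\|\;\leq\;C\;.
$$
For the other part write $f_\ell=(1_{[a,\infty)}-r_b)-(r_a-r_b)$ with $b>a+\ell$. By \eqref{eq-E2} and \eqref{eq-ramp}, $\|\chi''\eta(r_a-r_b)\|^2\leq C$. So \eqref{eq-E3} and \eqref{eq-E4} give
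$$
\Big\|\,\chi''\eta(f_\ell)\;+\;\imath\,\chi''\wH^{-1}\Big(\xi_a-\frac1\ell\sum_{b'=b+1}^{b+\ell}\xi_{b'}\Big)\Big\|\;\leq\;C\;.
$$
As $b'\to\infty$, $\xi_{b'}$ tends weakly to zero. This follows from \eqref{eq-central} for each $j_{b',x}$ at fixed depth, together with the uniform convergence of the sum over the depth. The operator $\chi''\wH^{-1}$ is bounded for fixed $\ell$. Letting $b\to\infty$ therefore yields $\|\chi''\eta(f_\ell)\|\leq I(a)^{1/2}+C$, as required.

\vspace{.2cm}

\noindent {\it Proof of} (iii). Let $U$ be the unitary of Theorem~\ref{theo-bec} for the step $r_a$, and put $\psi=U\wO$. Then $\psi\perp\wO$.

The state of $\psi$ is $\wo\circ\sigma_{r_a,-2\pi}$. Consider an observable localized at $x$. If $x_1$ is at distance $r$ from $[a,a+\ell]$, then by (L3) the twist acts on it up to $\Oo(r^{-\infty})$ like $\sigma_{0,-2\pi}$ or $\sigma_{1,-2\pi}$, and both are the identity. The same is trivially true if $x_2\leq-r$. If $x_2\geq r$, the twist acts up to $\Oo(r^{-\infty})$ like an automorphism preserving $\omega$, and \eqref{eq-edgestate} applies. This proves the localization statement.

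It remains to bound the energy. Take $b_n\to\infty$ and $W_n=\exp(2\pi\imath\,Q((r_a-r_{b_n})^{d_n}))$. By \eqref{eq-E1} and \eqref{eq-ramp}, one can choose $d_n\to\infty$ so that $W_n\wO$ has energy at most $C/\ell$. Write $W_n=Z_nU$. By \eqref{eq-twistlimit}, $Z_n$ asymptotically commutes with $\Aa$. The same is then true for $Z_n^*e^{\imath t\wH}Z_ne^{-\imath t\wH}$, for each $t$. Thus \eqref{eq-central} implies
$$
\langle W_n\wO,e^{\imath t\wH}W_n\wO\rangle\;-\;\langle Z_n\wO,e^{\imath t\wH}Z_n\wO\rangle\,\langle\psi,e^{\imath t\wH}\psi\rangle\;\to\;0\;.
$$
The product is the Fourier transform of a convolution of two probability measures on $[0,\infty)$. Integrating against the Cauchy density of width $s>0$ therefore gives the same relation with $e^{-s\wH}$ in place of $e^{\imath t\wH}$. Since $0\leq e^{-s\wH}\leq\one$, Jensen's inequality yields
$$
\langle\psi,e^{-s\wH}\psi\rangle\;\geq\;\limsup_n\;\langle W_n\wO,e^{-s\wH}W_n\wO\rangle\;\geq\;e^{-sC/\ell}\;.
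$$
Letting $s\downarrow0$ shows $\langle\psi,\wH\psi\rangle\leq C/\ell$. This completes the proof of Theorem~\ref{theo-main}.
\qed

\subsection{Proof of Theorem~\ref{theo-weak}}
\label{sec-weak}

The plan is to construct a dissipative dynamics which leaves all ground states nearly invariant and which forgets its initial state. Let $|\lambda|\leq1$.

\vspace{.2cm}

\noindent {\it Lowering operators.} Choose a Schwartz function $w$ such that $\hat w$ is real, equals $1$ on $[-\|h\|,-\Delta_0]$ and is supported in $(-\infty,-\Delta_0/2)$. Let $c_i$ run through all the operators $c(\delta_j)$ and $c^*(\delta_j)$, and let $x_i$ be the site of $c_i$. With $\alpha_t$ the dynamics of $H$, set
$$
K_i\;=\;\int w(t)\,\alpha_t(c_i)\,dt\;.
$$
In the representation of any ground state, $K_i$ lowers the energy by at least $\Delta_0/2$. So it annihilates all vectors in the spectral subspace of $[0,\Delta_0/2)$.

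For $\lambda=0$ these operators are $K_i^0=c(P^\perp\delta_j)$ or $c^*(P\delta_j)$. Therefore, for each generator $c$,
\begin{equation}
\label{eq-complete}
\sum_i\big(\{c,K_i^{0*}\}K_i^0+\{c,K_i^0\}K_i^{0*}\big)\;=\;c\;.
\end{equation}
By Duhamel's formula and (L2), $K_i-K_i^0$ is localized at $x_i$ with size $|\lambda|$.

Fix a finite box $\Lambda$, and let $L_i$ and $L_i^0$ be the tracial conditional expectations of $K_i$ and $K_i^0$ onto the algebra $\Aa_\Lambda$. They obey the same localization bounds, and their norms are summable in $i$. For $c\in\Aa_\Lambda$, the identity \eqref{eq-complete} remains true with $L_i^0$ in place of $K_i^0$. On $\Aa_\Lambda$ define
$$
\Ll B\;=\;\sum_i\Big(\pm L_i^*BL_i-\tfrac12\{L_i^*L_i,B\}\Big)\;,
$$
with the sign $+$ for even and $-$ for odd $B$. The even case is of Lindblad form, and multiplication by the parity operator brings the odd case into this form. Hence $e^{t\Ll}$ is a contraction on each of the two subspaces.

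\vspace{.2cm}

\noindent {\it Contraction of oscillations.} For even $B$ and $y\in\Lambda$ let $o_y(B)=\sum\|[c,B]\|$, where the sum runs over the generators $c$ at the site $y$. Averaging $B$ over conjugations by the Majorana operators of a set $S$ produces an operator which commutes with $\Aa_S$ and lies within $C\sum_{y\in S}o_y(B)$ of $B$. Decomposing $X$ into terms supported in balls, one finds for $X\in\Aa_\Lambda$ localized at $x$
\begin{equation}
\label{eq-osc}
\|[X,B]\|\;\leq\;\sum_{z\in\Lambda}\Oo(|x-z|^{-\infty})\,o_z(B)\;.
\end{equation}
A direct calculation shows that, for even $B$,
\begin{eqnarray*}
[c,\Ll B]-\Ll[c,B] & = & \tfrac12\sum_i\Big(\{c,L_i^*\}[B,L_i]+[B,L_i^*]\{c,L_i\}\\
& & \qquad\quad-\;L_i^*[B,\{c,L_i\}]-[B,\{c,L_i^*\}]L_i\Big)\;.
\end{eqnarray*}
For $\lambda=0$ the anticommutators are scalars, and the right side equals $-\frac12[c,B]$ by \eqref{eq-complete}. For general $\lambda$ and $c$ at the site $y$, (L1) and \eqref{eq-osc} bound the deviation from this value by $|\lambda|\sum_z\Oo(|y-z|^{-\infty})o_z(B)$. So there is a rapidly decreasing function $M$, independent of $\Lambda$ and $\lambda$, such that $B_t=e^{t\Ll}B$ satisfies
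$$
o_y(B_t)\;\leq\;e^{-t/2}\,o_y(B)+|\lambda|\int_0^te^{-(t-s)/2}\sum_zM(y-z)\,o_z(B_s)\,ds\;.
$$

Fix $\lambda_0\leq 1$ with $\lambda_0\sum_yM(y)\leq\frac18$. For every $n$ there is then an $r$ with $\lambda_0\sum_yM(y)(1+|y|/r)^n\leq\frac14$. Let $B$ be supported in $S\subset\Lambda$, and put $p(y)=(1+\dist(y,S)/r)^n$. As $p(y)\leq p(z)(1+|y-z|/r)^n$, Gronwall's lemma gives
\begin{equation}
\label{eq-contract}
\sum_yp(y)\,o_y(B_t)\;\leq\;e^{-t/4}\sum_yp(y)\,o_y(B)\;\leq\;C\,e^{-t/4}\,|S|\,\|B\|\;.
\end{equation}
In particular $B_t$ converges to a scalar $m_\Lambda(B)$. An odd $B$ is reduced to this case by multiplying it with an auxiliary Majorana operator. The commutators then become anticommutators, and $m_\Lambda(B)=0$.

\vspace{.2cm}

\noindent {\it Comparison of states.} Let $\omega'$ be a state whose GNS vector satisfies
\begin{equation}
\label{eq-dark}
\|L_i\,\Omega'\|\;=\;\Oo(\dist(x_i,\Lambda^c)^{-\infty})\;.
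\end{equation}
For even $B$ one has $\Ll B=\frac12\sum_i(L_i^*[B,L_i]+[L_i^*,B]L_i)$, and similarly for odd $B$. So \eqref{eq-osc} shows $|\omega'(\Ll B_t)|\leq C_n\sum_z\langle\dist(z,\Lambda^c)\rangle^{-n}o_z(B_t)$. If $S$ has distance $d$ from $\Lambda^c$, then $\langle\dist(z,\Lambda^c)\rangle^{-n}\leq C_n\,d^{-n}p(z)$. Integrating over $t$ with \eqref{eq-contract},
\begin{equation}
\label{eq-compare}
|\omega'(B)-m_\Lambda(B)|\;\leq\;C_n\,|S|\,\|B\|\,d^{-n}\;.
\end{equation}

Condition \eqref{eq-dark} holds in every box for the state of any unit vector annihilated by all the $K_i$. Letting $\Lambda\uparrow\ZM^2$ shows that all these states coincide. So the ground state $\omega$, which exists by compactness, is unique and hence pure. Moreover, every unit vector in the spectral subspace of $[0,\Delta_0/2)$ has the state $\omega$ and is therefore a multiple of $\Omega$. This is the Gap hypothesis.

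If $\wo$ is a ground state of $\wH$, then $\wO$ is annihilated by the lowering operators built from $\wH$. By (L3), \eqref{eq-dark} holds for $\wo$ in every box in which $\wH$ agrees with $H$. For large $x_2$ apply \eqref{eq-compare} to $\omega$ and $\wo$, with $S=B_{x_2/2}(x)$ and the box of half-width $3x_2/4$ around $x$. This gives \eqref{eq-edgestate}. The sites outside $\HM$ are empty in any ground state, so (ii) is proved.

\vspace{.2cm}

\noindent {\it The deformation.} Let $V_\Lambda$ consist of the terms of $V$ in a finite box. All of the above applies to $d\Gamma(h)+s\lambda V_\Lambda$, $s\in[0,1]$, with the same $\lambda_0$. These are bounded perturbations in the representation of $\omega_P$. As long as the lowest eigenvalue is isolated, its eigenvector defines a ground state, so that the gap is at least $\Delta_0/2$. By continuity in $s$ this holds on all of $[0,1]$.

The spectral flow \cite{BMNS,NSY1} transports the eigenvector along this path. Its generator is the sum over $x$ of the terms $\lambda\int W(t)\,\alpha^{s,\Lambda}_t(V_x)\,dt$, where $\alpha^{s,\Lambda}_t$ is the dynamics of the path and $W$ is a real, odd, rapidly decaying function depending only on $\Delta_0$. These terms are neutral, odd under $\tau$ and uniformly localized. By (L3) they converge as $\Lambda\uparrow\ZM^2$, and the flows converge pointwise to a symmetric deformation $\kappa$. As a limit of ground states, $\omega_P\circ\kappa$ is a ground state of $H$. Hence it equals $\omega$.
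\qed

\end{document}
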